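\documentclass[11pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{thG}{Theorem G}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thBKM}{Theorem BKM}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\ba}{\mathbf a}
\newcommand{\bp}{\mathbf p}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bg}{\boldsymbol\gamma}
\newcommand{\bxi}{\boldsymbol\xi}
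\newcommand{\ep}{\varepsilon}
\newcommand{\dz}[1]{\langle #1\rangle}

\begin{document}

\title{Multiplicatively badly approximable points on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every nondegenerate submanifold of $\R^n$ the points for which Littlewood's inequality fails, once it is strengthened by the factor $(\log q)^{n-1}\log\log q$, form a set of full Hausdorff dimension. More generally, the points that are not multiplicatively $\psi$-approximable have full dimension whenever the partial sums of Gallagher's series are $o(\log Q/\log\log Q)$. The simultaneous and dual inequalities are treated together, and the former may be inhomogeneous. We also solve Davenport's problem on all nondegenerate manifolds for arbitrary monotonic approximation functions. These results follow from one theorem on sparse families of boxes, which also contains the weighted and multiplicative convergence theorems of Beresnevich, Datta and Yang.
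\end{abstract}

\maketitle

\section{Introduction}

Theorems of Khintchine type say how well almost every point can be approximated by rationals. The hardest questions of the subject, such as those of Littlewood and Davenport, concern the null set that these theorems leave out. In this paper we study that set on submanifolds of $\R^n$, in the \emph{multiplicative} and \emph{weighted} settings.

Throughout, $n\ge2$, $\dz{y}$ is the distance from $y\in\R$ to $\Z$, and $\dim$ is Hausdorff dimension. An \emph{approximation function} is a non-increasing function $\R_+\to(0,1)$. Given such a function $\psi$ and a shift $\bg\in\R^n$, let $\cS_n^\times(\psi;\bg)$ be the set of $\by\in\R^n$ such that
\begin{equation}\label{eq:sim}
\prod_{i=1}^n\dz{qy_i-\gamma_i}<\psi(q)
\end{equation}
for infinitely many $q\in\N$. Its dual counterpart $\cD_n^\times(\psi)$ is the set of $\by$ such that
\begin{equation}\label{eq:dual}
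\dz{\ba\cdot\by}<\psi(\Pi_+(\ba)),\qquad\text{where}\quad \Pi_+(\ba):=\prod_{i=1}^n\max\{1,|a_i|\},
\end{equation}
for infinitely many $\ba\in\Z^n$. In the weighted setting, $\cS_n(\psi_1,\dots,\psi_n;\bg)$ consists of those $\by$ for which
$$
\dz{qy_i-\gamma_i}<\psi_i(q)\qquad(1\le i\le n)
$$
has infinitely many solutions $q\in\N$. We call $\by$ \emph{$(\psi_1,\dots,\psi_n;\bg)$-badly approximable} if it lies outside $\cS_n(c\psi_1,\dots,c\psi_n;\bg)$ for some $c>0$.

The size of the multiplicative sets is governed by
$$
\Sigma_\psi(Q):=\sum_{q\le Q}\psi(q)(\log q)^{n-1}.
$$

\begin{thG}[Gallagher \cite{Gal}]
The set $\cS^\times_n(\psi;\mathbf 0)$ is Lebesgue null if $\Sigma_\psi$ is bounded, and has null complement otherwise.
\end{thG}

Littlewood's conjecture says that this complement is empty for $\psi(q)=\ep/q$. It is known to have dimension zero \cite{EKL}. However, the complement stays nonempty far into the range of divergence. For large $q$ write
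$$
h(q):=q(\log q)^{n-1}\log\log q .
$$

\begin{thB}[Badziahin \cite{Bad} for $n=2$, Fregoli and Kleinbock \cite{FK} in general]
There are $\by\in\R^n$ with $\liminf_{q\to\infty}h(q)\prod_{i=1}^n\dz{qy_i}>0$.
\end{thB}

Beresnevich, Datta and Yang \cite{BDY} proved the convergence half of Theorem~G on every manifold that is nondegenerate in the sense of \cite{KM}. Our first result continues their theorem all the way to Theorem~B.

\begin{theorem}[\textsc{Multiplicative approximation beyond convergence}]\label{thm:mult}
Let $\cM$ be a nondegenerate submanifold of $\R^n$. There is $C>0$ such that for every approximation function $\psi$ and every $\bg\in\R^n$
\begin{equation}\label{eq:main}
\dim\Big(\cM\setminus\big(\cS_n^\times(\psi;\bg)\cup\cD_n^\times(\psi)\big)\Big)\ \ge\ \dim\cM-C\limsup_{Q\to\infty}\frac{\log\log Q}{\log Q}\,\Sigma_\psi(Q).
\end{equation}
If $\Sigma_\psi$ is bounded, then the set on the left contains almost every point of $\cM$.
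\end{theorem}

\begin{corollary}[\textsc{Multiplicatively badly approximable points}]\label{cor:mad}
For every nondegenerate $\cM\subset\R^n$ and every $\bg\in\R^n$, the set of $\by\in\cM$ such that
$$
\liminf_{q\to\infty}\,h(q)\prod_{i=1}^n\dz{qy_i-\gamma_i}>0
\qquad\text{and}\qquad
\liminf_{\ba\in\Z^n,\ \ba\to\infty}h(\Pi_+(\ba))\,\dz{\ba\cdot\by}>0
$$
has dimension $\dim\cM$.
\end{corollary}

For example, take the curve $(x,\dots,x^n)$. For a set of real $x$ of dimension one we get
$$
|a_0+a_1x+\dots+a_nx^n|\gg_x h(\Pi_+(\ba))^{-1}
$$
for all integer polynomials with $\Pi_+(\ba)$ large. The metric theory \cite{BKM} needs a power of the logarithm greater than $n$ here.

\begin{theorem}[\textsc{Davenport's problem for arbitrary functions}]\label{thm:weight}
Let $\cM$ be a nondegenerate submanifold of $\R^n$. Suppose that we are given finitely many tuples $(\psi_1,\dots,\psi_n;\bg)$, in each of which the $\psi_i$ are approximation functions with $q\psi_1(q)\cdots\psi_n(q)$ bounded. Then the points of $\cM$ that are badly approximable for all these tuples form a set of dimension $\dim\cM$.

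If $\sum_q\psi_1(q)\cdots\psi_n(q)<\infty$, then almost no point of $\cM$ lies in $\cS_n(\psi_1,\dots,\psi_n;\bg)$.
\end{theorem}

Both theorems come from Theorem~\ref{thm:general} below, which applies to any sufficiently sparse family of Diophantine inequalities. We prove it in \S\S\ref{sec:one}--\ref{sec:general}. Theorem~\ref{thm:mult} and its corollary are deduced in \S\ref{sec:mult}, and Theorem~\ref{thm:weight} in \S\ref{sec:weight}.

\subsection{Previous results and comparison}

We begin with statements about almost all points. The dual multiplicative convergence theorem on nondegenerate manifolds is due to Bernik, Kleinbock and Margulis \cite{BKM}. The simultaneous one was proved in \cite{BDY} and, for smooth manifolds, by Chow, Srivastava, Technau and Yu \cite{CSTY}. The weighted convergence theorem is also in \cite{BDY}, following the unweighted case in \cite{BY}. For $\bg=\mathbf 0$, the final assertions of Theorems~\ref{thm:mult} and~\ref{thm:weight} are these known results. Datta and Jana \cite{DJ} recently proved the divergence half of Theorem~G on nondegenerate $C^3$ planar curves. So on such curves, for $\bg=\mathbf 0$, the set in Corollary~\ref{cor:mad} is null.

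Next we turn to exceptional points in $\R^n$. For $n=2$, Bugeaud and Moshchevitin \cite{BM} obtained Theorem~B with $q(\log q)^2$ in place of $h(q)$, using the method of Peres and Schlag \cite{PS}. Badziahin and Velani \cite{BV11} reached the factor $\log q\log\log q$ in the mixed Littlewood problem. They conjectured that, in the plane, $\log q$ is the exact threshold. Badziahin \cite{Bad} then proved Theorem~B for $n=2$, with full dimension, on vertical lines through badly approximable numbers. The extension to all $n$ is in \cite{FK}. These papers concern independent coordinates or coordinate fibres. Corollary~\ref{cor:mad} attains the same function $h$ on every nondegenerate manifold, whatever its codimension.

Davenport asked whether a curve or manifold contains badly approximable points. For $\psi_i(q)=q^{-\tau_i}$ this was settled by Badziahin and Velani \cite{BV14} for planar curves and by Beresnevich \cite{Ber} for analytic nondegenerate manifolds. See \cite{Yang,BNY,DS} for weaker smoothness assumptions, winning properties and shifts. Theorem~\ref{thm:weight} allows arbitrary monotonic functions and needs no smoothness beyond that in the definition of nondegeneracy. The multiplicative problem is harder than the weighted one because all weights must be handled at once, including those close to the boundary of the simplex.

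\subsection{Further remarks}

The proof uses the one-sided Lov\'asz local lemma, as in \cite{PS}. For this we must estimate the density of each excluded set inside \emph{every} cube that is only slightly larger than its natural scale. Lattice point counting gives the right estimate except in some irregular cubes, and these have to be removed as well. The removal of auxiliary sets at many scales goes back to \cite{BV11,Ber}, and counting by duality near a tangent plane is as in \cite{BY,BDY}.

What is specific to our argument is a chain of conditions in which rational points and linear forms control each other (\S\ref{sec:one}). If there is no small linear form with small gradient, then rational points can be counted. If there is no very close rational point, then linear forms can be counted. Each link is elementary and is uniform in the weights. Quantitative nondivergence is needed only to terminate the chain.

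We do not remove the factor $\log\log q$, and we do not prove a converse to \eqref{eq:main}. If the inequalities behaved independently, the dimension would begin to drop when $\Sigma_\psi(Q)\asymp\log Q$. Heuristically, then, the exponent $n-1$ in Corollary~\ref{cor:mad} is the right one.

\section{Set-up, notation and auxiliary statements}

\subsection{The main result for nondegenerate maps}\label{sec:setup}

Let $N:=n+1$, let $\mu$ be Lebesgue measure on $\R^d$, and let $\|\cdot\|$ be the sup-norm. A map $F=(f_1,\dots,f_n)$ from an open subset of $\R^d$ to $\R^n$ is \emph{$l$-nondegenerate} at $\bx$ if it is $C^l$ near $\bx$ and its partial derivatives at $\bx$ of orders $1,\dots,l$ span $\R^n$. A manifold is \emph{nondegenerate} if, near almost every point, it has a parametrisation with this property for some $l$. We may take the parametrisation to be $C^2$, since $l=1$ occurs only for open subsets of $\R^n$.

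The derivative of a differentiable function vanishes at every density point of its zero set. So, on an open set where $F$ is $l$-nondegenerate, all derivatives of $f_i$ of orders $1,\dots,l$ vanish almost everywhere on $\{\nabla f_i=\mathbf 0\}$. Hence this set is null.

From now on we fix a point at which $F$ is $l$-nondegenerate, with $l\ge2$, and at which no $\nabla f_i$ vanishes. We fix a closed ball $B_0$ about it, so small that Theorem~BKM below holds for $B_0$, the derivatives of $F$ of orders one and two are bounded on $B_0$, and
\begin{equation}\label{eq:grad}
\|\nabla f_i(\bx)\|\gg1\qquad(\bx\in B_0,\ 1\le i\le n).
\end{equation}
In \S\S2--4, implied constants depend only on $F$ and $B_0$.

\begin{definition}
A \emph{box} is a triple $\sigma=(\bt,\ell,\bg)\in\Z_{\ge0}^n\times\N\times\R^n$. We write
$$
T:=t_1+\dots+t_n,\qquad t_*:=\max_it_i,\qquad s:=T+t_*.
$$
The \emph{volume} of $\sigma$ is $v(\sigma):=2^{-\ell}$ and its \emph{level} is $k(\sigma):=s+\ell$. A point $\by\in\R^n$ \emph{hits} $\sigma$ if there is $q\in\N$ with
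\begin{equation}\label{eq:hitS}
2^{T-\ell-1}<q\le2^{T-\ell},\qquad \dz{qy_i-\gamma_i}\le2^{-t_i}\quad(1\le i\le n),
\end{equation}
or there is $\ba\in\Z^n\setminus\{\mathbf 0\}$ with
\begin{equation}\label{eq:hitD}
\dz{\ba\cdot\by}\le2^{-T-\ell},\qquad |a_i|\le2^{t_i}\quad(1\le i\le n).
\end{equation}
A family $\cF$ of boxes is \emph{$\eta$-sparse} if every $\sigma=(\bt,\ell,\bg)\in\cF$ satisfies $\ell\le s/(10N)$ and
\begin{equation}\label{eq:sparse}
\sum_{\substack{\sigma'\in\cF\\ k(\sigma)-4N\ell\,\le\, k(\sigma')\,\le\, k(\sigma)}}v(\sigma')\le\eta .
\end{equation}
\end{definition}

Note that $s/2\le T\le s$ and $t_*\ge s/N$. In an $\eta$-sparse family the boxes of any one level have total volume at most $\eta$. In particular there are finitely many of them.

A \emph{cell of level $k$} is a half-open dyadic cube in $\R^d$ of side $2^{-k}$.

\begin{theorem}\label{thm:general}
There is $C=C(F,B_0)\ge1$ with the following property. Let $B$ be a cell with $\overline B\subset B_0$ and let $0<\ep<1$. Then there is $s_0$ such that, for every $0<\eta\le1/C$ and every $\eta$-sparse family $\cF$ of boxes with $s\ge s_0$, the set
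$$
X(\cF):=\{\bx\in\overline B: F(\bx)\text{ hits no box of }\cF\}
$$
satisfies
\begin{equation}\label{eq:meas}
\mu(X(\cF))\ge(1-\ep)\exp\Big(-C\sum_{\sigma\in\cF}v(\sigma)\Big)\mu(B)
\end{equation}
and
\begin{equation}\label{eq:dim}
\dim X(\cF)\ge d-C\eta .
\end{equation}
\end{theorem}

\subsection{Quantitative nondivergence}

We use the following result.

\begin{thBKM}[{\cite[Theorem 1.4]{BKM}}]
Let $F$ be $l$-nondegenerate at a point. For every ball $B_0$ in a sufficiently small neighbourhood of that point there is $E>0$ such that the following holds. Let $0<\delta\le1$, $K>0$ and $T_1,\dots,T_n\ge1$ satisfy
$$
\Pi:=\frac{\delta KT_1\cdots T_n}{\max_iT_i}\le1 .
$$
Then the set of $\bx\in B_0$ for which some $\ba\in\Z^n\setminus\{\mathbf 0\}$ satisfies
$$
\dz{\ba\cdot F(\bx)}<\delta,\qquad\|\nabla(\ba\cdot F)(\bx)\|<K,\qquad|a_i|<T_i\quad(1\le i\le n)
$$
has measure at most $E\max\{\delta,\Pi^{1/(n+1)}\}^{1/(d(2l-1))}\mu(B_0)$.
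\end{thBKM}

\subsection{Geometry of numbers}

Let $K^\circ$ denote the polar of a symmetric convex body $K\subset\R^N$.

\begin{lemma}\label{lem:gon}
Suppose that $cK^\circ$ contains no nonzero integer point, where $c>0$. Then there is $C'=C'(c,N)$ such that
$$
\sum_{\mathbf v\in\Z^N}W(\mathbf v)\le\int_{\R^N}W^*(\mathbf z)\,d\mathbf z
$$
whenever $W,W^*\ge0$ are measurable and $W^*(\mathbf z)\ge W(\mathbf z')$ for all $\mathbf z'\in\mathbf z+C'K$. In particular, a bounded dilate of $K$ contains $O(\operatorname{vol}K)$ integer points.
\end{lemma}

\begin{proof}
By Mahler's inequality $\lambda_N(K)\lambda_1(K^\circ)\le N!$ for successive minima \cite[Chapter VIII]{Cas}, the body $(N!/c)K$ contains $N$ independent integer vectors. So $C'K$, with $C'=N\cdot N!/c$, contains a measurable fundamental domain $\Omega$ of $\Z^N$. Since $W(\mathbf v)\le W^*(\mathbf z)$ for $\mathbf z\in\mathbf v+\Omega$, it remains to integrate over $\mathbf v+\Omega$ and sum over $\mathbf v$.
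\end{proof}

\subsection{A local lemma}

Fix a cell $B$ of level $k_0$ with $\overline B\subset B_0$. All cells below lie in $B$. The \emph{density} of a set $E$ in a cell $J$ is $\mu(E\cap J)/\mu(J)$. The next statement is a form of the local lemma used in \cite{PS}.

\begin{lemma}\label{lem:LLL}
Let $E_1,\dots,E_r\subset B$. Suppose that $E_i$ is a union of cells of level $k_i$ and has density at most $p_i$ in every cell of level $j_i$, where $k_0\le j_i\le k_i$. Suppose that there are weights $x_i\in(0,\frac12]$ with
\begin{equation}\label{eq:LLL}
p_i\le x_i\exp\Big(-2\sum_{i':\ j_i<k_{i'}\le k_i}x_{i'}\Big)\qquad(1\le i\le r).
\end{equation}
Then $\mu\big(B\setminus\bigcup_iE_i\big)\ge\exp\big(-2\sum_ix_i\big)\mu(B)$.
\end{lemma}

\begin{proof}
Order the sets so that $k_1\le\dots\le k_r$, and put $S_i:=B\setminus\bigcup_{i'<i}E_{i'}$. Since $1-x\ge e^{-2x}$ on $[0,\frac12]$, it suffices to prove by induction that $\mu(E_i\cap S_i)\le x_i\mu(S_i)$. Let $m\le i$ be maximal such that $k_{i'}\le j_i$ for all $i'<m$. Then $S_m$ is a union of cells of level $j_i$, and it contains $S_i$. By the induction hypothesis and \eqref{eq:LLL},
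\[
\mu(E_i\cap S_i)\le p_i\mu(S_m)\le p_i\mu(S_i)\prod_{m\le i'<i}(1-x_{i'})^{-1}\le x_i\mu(S_i).\qedhere
\]
\end{proof}

\subsection{Further notation}

For $A\subset\overline B$, let $A^{[k]}$ be the union of the cells of level $k$ whose closures meet $A$. Then
\begin{equation}\label{eq:closure}
\overline{B\setminus A^{[k]}}\cap A=\varnothing .
\end{equation}

Given $\bt$, put $R:=\prod_i[-2^{-t_i},2^{-t_i}]$ and $\Delta_\beta:=[-2^{\beta-t_*},2^{\beta-t_*}]^d$. Let $F'(\bx)$ be the Jacobian matrix of $F$. Define two convex bodies in $\R^N$:
\begin{align*}
K_\bx(\alpha,\beta)&:=\big\{(q,\bp):\ |q|\le2^{T-\alpha},\ \ qF(\bx)-\bp\in R+F'(\bx)\Delta_\beta\big\},\\
K^*_\bx(\alpha,\beta)&:=\big\{(a_0,\ba):\ |a_0+\ba\cdot F(\bx)|\le2^{\alpha-T},\ \ \|\nabla(\ba\cdot F)(\bx)\|\le2^{t_*-\beta},\ \ |a_i|\le2^{t_i}\big\}.
\end{align*}
Since $a_0q+\ba\cdot\bp=q(a_0+\ba\cdot F(\bx))-\ba\cdot(qF(\bx)-\bp)$, the support function of $K_\bx(\alpha,\beta)$ is
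$$
2^{T-\alpha}|a_0+\ba\cdot F(\bx)|+\sum_{i=1}^n2^{-t_i}|a_i|+2^{\beta-t_*}\sum_{j=1}^d|\partial_j(\ba\cdot F)(\bx)|.
$$
Therefore
\begin{equation}\label{eq:polar}
K_\bx(\alpha,\beta)^\circ\subset K^*_\bx(\alpha,\beta)\subset(N+d)K_\bx(\alpha,\beta)^\circ .
\end{equation}
Choose $i$ with $t_i=t_*$. By \eqref{eq:grad}, once the other coordinates of $\ba$ are fixed, the gradient condition confines $a_i$ to an interval of length $\ll2^{t_*-\beta}$. Hence
\begin{equation}\label{eq:vol}
\operatorname{vol}K^*_\bx(\alpha,\beta)\ll2^{\alpha-\beta}.
\end{equation}

\section{The points that hit one box}\label{sec:one}

The aim of this section is to cover the points that hit a given box by sets to which Lemma~\ref{lem:LLL} applies. Throughout, $\bt$ is fixed, $s$ is sufficiently large in terms of $F$, $B_0$ and $B$, and
$$
U:=\lfloor s/(10N)\rfloor .
$$

\subsection{Two conditions}

For $u\in\N$ we consider the following conditions on a point $\bx\in\overline B$.
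\begin{itemize}
\item[$P(u)$:] there is no $q\in\N$ with $q\le2^{T-Nu}$ and $\dz{qf_i(\bx)}\le2^{u-t_i}$ for all $i$.
\item[$D(u)$:] the body $K^*_\bx(u,2u)$ contains no nonzero integer point.
\end{itemize}
Each condition excludes integer points from a region of volume $O(2^{-u})$. The next two lemmas show that each can be used to bound the set where the other fails.

\subsection{Counting rational points}

\begin{lemma}\label{lem:points}
Let $1\le w\le NU$ and $u\ge0$ be integers, and let $\bg\in\R^n$. Let $A$ be the set of $\bx\in\overline B$ at which $D(w)$ holds and some $q\in\N$ satisfies
$$
2^{T-w-N}<q\le2^{T-w},\qquad\dz{qf_i(\bx)-\gamma_i}\le2^{u-t_i}\quad(1\le i\le n).
$$
Then, for $k\ge s$, the set $A^{[k]}$ has density $\ll2^{nu-w}$ in every cell $J$ of level $s-3w$.
\end{lemma}

\begin{proof}
We may suppose that there is a point $\bx_0\in A\cap\overline J$. Put $G:=F'(\bx_0)$ and $\Delta:=\Delta_{2w}$.

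Let $\bx\in A^{[k]}\cap J$. It lies within $2^{-s}$ of a point of $A$; let $q$ be a denominator for that point. Moving by $2^{-s}$ changes $qF$ by $O(2^{T-s})=O(2^{-t_*})$. Moreover, since $5w\le s$,
$$
q\|\bx-\bx_0\|^2\le2^{T+5w-2s}\le2^{-t_*}.
$$
By Taylor's formula there are a constant $c_1\ll1$ and $\bp\in\Z^n$ with
$$
qF(\bx_0)-\bp-\bg+G\bxi\in c_12^uR,\qquad\text{where}\quad\bxi:=q(\bx-\bx_0)\in\Delta .
$$
As $q^d\mu(J)\asymp\mu(\Delta)$, the density in question is $\ll\sum_{(q,\bp)\in\Z^N}W(q,\bp)$, where for $(q,\bp)\in\R^N$
$$
W(q,\bp):=\frac{\mathbf 1_{\{|q|\le2^{T-w}\}}}{\mu(\Delta)}\,\mu\big\{\bxi\in\Delta:\ qF(\bx_0)-\bp-\bg+G\bxi\in c_12^uR\big\}.
$$

By $D(w)$ at $\bx_0$ and \eqref{eq:polar}, Lemma~\ref{lem:gon} applies to $K=K_{\bx_0}(w,2w)$. Adding an element of $C'K$ to $(q,\bp)$ changes $q$ by at most $C'2^{T-w}$, and changes $qF(\bx_0)-\bp$ by an element of $C'R+C'G\Delta$. So, for a suitable $c_2\ll1$, we may take
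$$
W^*(q,\bp):=\frac{\mathbf 1_{\{|q|\le c_22^{T-w}\}}}{\mu(\Delta)}\,\mu\big\{\bxi\in c_2\Delta:\ qF(\bx_0)-\bp-\bg+G\bxi\in c_22^uR\big\}.
$$
Integrating first over $\bp$, we obtain $\int W^*\ll2^{T-w}\operatorname{vol}(2^uR)\ll2^{nu-w}$.
\end{proof}

\subsection{Counting linear forms}

Fix $1\le M\ll1$ such that $\|\nabla(\ba\cdot F)\|\le M\|\ba\|$ on $B_0$ for all $\ba$.

\begin{lemma}\label{lem:forms}
Let $1\le w\le2U$, $0\le\beta\le w$ and $\alpha\le w$ be integers. Let $A$ be the set of $\bx\in\overline B$ at which $P(w)$ holds and some function $g=a_0+\ba\cdot F$, with $(a_0,\ba)\in\Z^N$ and $|a_i|\le2^{t_i}$ for $1\le i\le n$, satisfies
\begin{equation}\label{eq:g}
|g(\bx)|\le2^{\alpha-T},\qquad 2^{t_*-\beta-2}\le\|\nabla g(\bx)\|\le M2^{t_*-\beta}.
\end{equation}
Then, for $k\ge\max\{s,s-\alpha\}$, the set $A^{[k]}$ has density $\ll2^{\alpha-\beta}$ in every cell $J$ of level $s-Nw-\beta$.
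\end{lemma}

\begin{proof}
Again let $\bx_0\in A\cap\overline J$. The side $\rho=2^{Nw+\beta-s}$ of $J$ satisfies
$$
2^\beta\rho\le2^{2(N+2)U-s}\le2^{-s/2}\qquad\text{and}\qquad2^{t_*-\beta}\rho=2^{Nw-T}.
$$

Suppose that $g$ satisfies \eqref{eq:g} at some point of $\overline J$. Its second derivatives are $O(2^{t_*})$, so $\nabla g$ varies on $\overline J$ by $O(2^{t_*-\beta-s/2})$. Thus $\|\nabla g\|\ll2^{t_*-\beta}$ on $\overline J$, and one fixed partial derivative of $g$ has absolute value $\gg2^{t_*-\beta}$ throughout $\overline J$. On every cell of level $k$ whose closure contains a solution of \eqref{eq:g} we have
$$
|g|\ll2^{\alpha-T}+2^{t_*-k}\ll2^{\alpha-T}.
$$
By Fubini's theorem, the union of these cells has density
$$
\ll\frac{2^{\alpha-T}}{2^{t_*-\beta}\rho}=2^{\alpha-Nw}
$$
in $J$. Also $|g(\bx_0)|\ll2^{Nw-T}$, so $(a_0,\ba)$ lies in a bounded dilate of $K^*_{\bx_0}(Nw,\beta)$.

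It remains to count the integer points in this dilate. Let $c>0$ be a small constant and let $(q,\bp)$ be an integer point of $cK_{\bx_0}(Nw,\beta)$. Since $\beta\le w\le t_*$, for every $i$ we have
$$
|qf_i(\bx_0)-p_i|\le c\big(2^{-t_i}+O(2^{w-t_*})\big)<\min\{1,2^{w-t_i}\}.
$$
Condition $P(w)$ at $\bx_0$ gives $q=0$, and then $\bp=\mathbf 0$. So Lemma~\ref{lem:gon} applies to the polar of $K_{\bx_0}(Nw,\beta)$. By \eqref{eq:polar} and \eqref{eq:vol}, there are $\ll2^{Nw-\beta}$ functions $g$ to consider. Multiplying the two estimates completes the proof.
\end{proof}

\subsection{Dealing with large $u$}

Let $A(\bt)$ be the set of $\bx\in\overline B$ at which $P(u)$ or $D(u)$ fails for some $U<u\le NU$.

\begin{lemma}\label{lem:top}
There is $\kappa=\kappa(n,d,l)>0$ such that $\mu(A(\bt)^{[s]})\le2^{-\kappa s}$.
\end{lemma}

\begin{proof}
Let $U<u\le NU$. Then $u\asymp s$ and $2u\le T$.

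Suppose that $\bx\in B$ is within $2^{-s}$ of a point where $D(u)$ fails. The integer point concerned has $\ba\ne\mathbf 0$, because $u<T$. At $\bx$ it satisfies
$$
\dz{\ba\cdot F(\bx)}\ll2^{u-T},\qquad\|\nabla(\ba\cdot F)(\bx)\|\ll2^{t_*-2u},\qquad|a_i|\le2^{t_i}.
$$
So $\bx$ lies in a set as in Theorem~BKM with $\delta\ll2^{-u}$ and $\Pi\ll2^{-u}$.

Now suppose that $\bx\in B$ is within $2^{-s}$ of a point where $P(u)$ fails. Then there are an integer $0\le m\le T-Nu$ and $(q,\bp)\in\Z^N$ with
$$
2^{m-1}<q\le2^m,\qquad|qf_i(\bx)-p_i|\ll2^{u-t_i}\quad(1\le i\le n).
$$
Define $\lambda>0$ by $\sum_i\max\{t_i-\lambda,0\}=m+1$. Then $T-n\lambda\le m+1$, whence
$$
\lambda\ge u+(u-1)/n .
$$
There are at least $2^{m+1}>q$ integer vectors with $0\le a_i\le2^{t_i-\lambda}$ for all $i$. Two of them give the same value of $\ba\cdot\bp$ modulo $q$. Their difference is a vector $\ba\ne\mathbf 0$ with $|a_i|\le2^{t_i-\lambda}$ and $q\mid\ba\cdot\bp$. Hence
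$$
\dz{\ba\cdot F(\bx)}\le\frac1q\sum_i|a_i|\,|qf_i(\bx)-p_i|\ll2^{u-\lambda-m}.
$$
So $\bx$ lies in a set as in Theorem~BKM with
$$
T_i=2^{1+\max\{t_i-\lambda,0\}},\qquad K=M\max_iT_i,\qquad\delta\asymp2^{u-\lambda-m}.
$$
Here both $\delta$ and $\Pi$ are $\ll2^{u-\lambda}\ll2^{-u/n}$.

Altogether $A(\bt)^{[s]}$ is covered by $O(s^2)$ sets. By Theorem~BKM, each has measure $\ll2^{-2\kappa s}$ for some $\kappa=\kappa(n,d,l)>0$. As $s$ is large, the lemma follows.
\end{proof}

\subsection{Closing the chain}

\begin{proposition}\label{prop:box}
There is $C_1=C_1(F,B_0)\ge1$ with the following property. For every box $\sigma=(\bt,\ell,\bg)$ with $\ell\le U$ there are sets $A(\sigma,u)\subset\overline B$, $\ell\le u\le U$, such that
\begin{itemize}
\item[(i)] every $\bx\in\overline B$ for which $F(\bx)$ hits $\sigma$ lies in $A(\bt)\cup\bigcup_uA(\sigma,u)$;
\item[(ii)] $A(\sigma,u)^{[k(\sigma)]}$ has density at most $C_12^{-u}$ in every cell of level $s-3Nu$.
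\end{itemize}
\end{proposition}

\begin{proof}
For $\ell\le u\le U$ define subsets of $\overline B$ by
\begin{align*}
A_u'&:=\{P(u)\text{ fails, while }P(u+1)\text{ and }D(Nu)\text{ hold}\},\\
A_u''&:=\{D(u)\text{ fails, while }D(u+1)\text{ and }P(2u)\text{ hold}\},\\
H&:=\{F(\bx)\text{ hits }\sigma,\text{ while }D(\ell)\text{ and }P(2\ell)\text{ hold}\}.
\end{align*}
Put $A(\sigma,u):=A'_u\cup A''_u$ for $u>\ell$, and $A(\sigma,\ell):=A'_\ell\cup A''_\ell\cup H$.

Let $\bx$ lie outside $A(\bt)$ and outside all $A(\sigma,u)$. Then $P(u)$ and $D(u)$ hold for $U<u\le NU$. If $\ell\le u\le U$, then $u+1$, $2u$ and $Nu$ all lie in $(u,NU]$. So, by downward induction, both conditions hold for $\ell\le u\le NU$. Since $\bx\notin H$, the point $F(\bx)$ does not hit $\sigma$. This proves (i).

For (ii), note that a density bound in all cells of one level implies the same bound in all larger cells. Every level that occurs below is at least $s-3Nu$.

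At a point of $A'_u$, a denominator violating $P(u)$ exceeds $2^{T-Nu-N}$, since $P(u+1)$ holds. Lemma~\ref{lem:points} with $w=Nu$ and $\bg=\mathbf 0$ gives density $\ll2^{nu-Nu}=2^{-u}$.

At a point of $A''_u$, a form violating $D(u)$ has gradient of norm greater than $2^{t_*-2u-2}$, since $D(u+1)$ holds. Lemma~\ref{lem:forms} with $w=\beta=2u$ and $\alpha=u$ gives density $\ll2^{-u}$.

Finally let $u=\ell$ and consider $H$. The part where \eqref{eq:hitS} holds contributes $\ll2^{-\ell}$, by Lemma~\ref{lem:points} with parameters $(w,u)=(\ell,0)$. Where \eqref{eq:hitD} holds, condition $D(\ell)$ gives
$$
2^{t_*-2\ell}<\|\nabla(\ba\cdot F)(\bx)\|\le M2^{t_*}.
$$
Thus \eqref{eq:g} holds with $\alpha=-\ell$ and some integer $0\le\beta\le2\ell$. By Lemma~\ref{lem:forms} with $w=2\ell$, this part contributes $\ll\sum_{\beta\ge0}2^{-\ell-\beta}\ll2^{-\ell}$.
\end{proof}

\section{Sparse families: proof of Theorem \ref{thm:general}}\label{sec:general}

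\subsection{Choosing the weights}

Put $C_2:=e^2C_1$. We take $C\ge16C_2$ so large that $\eta\le1/C$ implies
\begin{equation}\label{eq:eta}
24NC_2\eta\le\tfrac13\qquad\text{and}\qquad8C_2\eta\le\kappa/4 .
\end{equation}
Consider the following countable collection of sets, with the data required by Lemma~\ref{lem:LLL}:
$$
\begin{array}{c|c|c|c|c}
\text{set}&k&j&p&x\\ \hline
\rule{0ex}{3ex}A(\sigma,u)^{[k(\sigma)]}&s+\ell&s-3Nu&C_12^{-u}&C_22^{-(u+\ell)/2}\\
\rule{0ex}{3ex}A(\bt)^{[s]}&s&k_0&2^{-\kappa s}/\mu(B)&2^{-\kappa s/2}
\end{array}
$$
In the first row $\sigma\in\cF$ and $\ell\le u\le U$. In the second, $\bt$ runs over the vectors with $s\ge s_0$. The values of $p$ come from Proposition~\ref{prop:box} and Lemma~\ref{lem:top}.

We take $s_0$ so large that the results of \S\ref{sec:one} apply, that $s-3NU\ge k_0$, and that the weights in the second row sum to at most $\ep/4$. This is possible because at most $(s+1)^n$ vectors $\bt$ share a value of $s$. The weights attached to one box $\sigma$ sum to at most $4C_2v(\sigma)\le4C_2\eta<\frac12$.

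We now verify \eqref{eq:LLL}, leaving room for further sets of total weight at most $\frac14$.

For a set in the first row, the range $(j,k]$ consists of levels that occur in \eqref{eq:sparse} and of at most $3N(u-\ell)$ others. So the sum in \eqref{eq:LLL} is at most
$$
4C_2\eta\big(1+3N(u-\ell)\big)+\tfrac12 .
$$
By \eqref{eq:eta}, the right-hand side of \eqref{eq:LLL} is at least
$$
C_22^{-(u+\ell)/2}\,e^{-2}\,2^{-(u-\ell)/2}=C_12^{-u},
$$
as required.

Next, for any $k$,
\begin{equation}\label{eq:total}
\text{the sets of level at most $k$ have total weight at most }\ 4C_2\eta k+\tfrac12 .
\end{equation}
So, for a set in the second row, the right-hand side of \eqref{eq:LLL} is at least $2^{-\kappa s/2}e^{-\kappa s/4-1}$. This exceeds $2^{-\kappa s}/\mu(B)$ once $s_0$ is large.

\subsection{The measure bound}

Enumerate the collection, and let $S_r$ be the complement in $B$ of its first $r$ members. By \eqref{eq:closure} and Proposition~\ref{prop:box}(i), the compact set
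$$
\cK:=\bigcap_r\overline{S_r}
$$
is contained in $X(\cF)$. Lemma~\ref{lem:LLL} gives
$$
\mu(S_r)\ge\exp\Big(-\frac\ep2-8C_2\sum_{\sigma\in\cF}v(\sigma)\Big)\mu(B).
$$
Letting $r\to\infty$ proves \eqref{eq:meas}.

\subsection{The dimension bound}

Let $\theta:=16C_2\eta<1$, and suppose that $\cK$ has zero $(d-\theta)$-dimensional Hausdorff measure. Cover $\cK$ by finitely many small open balls, and replace each ball by boundedly many cells of comparable size. In this way we find an open set $O\supset\cK$ and finitely many cells $J_m$, whose levels $k_m$ are as large as we please, such that
$$
O\cap B\subset\bigcup_mJ_m\qquad\text{and}\qquad\sum_m2^{-(d-\theta)k_m}\le\tfrac14 .
$$
Add each $J_m$ to the collection, with
$$
k=k_m,\qquad j=k_0,\qquad p=2^{-dk_m}/\mu(B),\qquad x=2^{-(d-\theta)k_m}.
$$
By \eqref{eq:total}, condition \eqref{eq:LLL} for $J_m$ follows from
$$
2^{-\theta k_m}\le\mu(B)\,e^{-8C_2\eta k_m-1},
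$$
which is true for large $k_m$. For the other sets we have already left room.

By Lemma~\ref{lem:LLL}, the set $S_r\setminus\bigcup_mJ_m$ is nonempty for every $r$. So the nested compact sets $\overline{S_r}\setminus O$ are nonempty, and hence $\cK\setminus O\neq\varnothing$. This is a contradiction. Therefore $\dim\cK\ge d-\theta$, which proves \eqref{eq:dim}. \qed

\section{Multiplicative approximation}\label{sec:mult}

In the last two sections $F$ is a local parametrisation of $\cM$ and $d=\dim\cM$. As shown in \S\ref{sec:setup}, almost every point is the centre of an admissible ball $B_0$. We may assume that $F$ is bi-Lipschitz on $B_0$, so that it preserves dimension. For the statements about dimension one such ball is enough.

\subsection{Choosing the boxes}

Let $\omega$ be the upper limit in \eqref{eq:main}. We may suppose that $\omega<\infty$. By monotonicity $Q\psi(Q)(\log Q)^{n-1}\ll\Sigma_\psi(Q)$, so $Q\psi(Q)\to0$. For integers $m\ge m_0$, with $m_0$ large, put
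$$
v_m:=2^{m+n}\psi(2^{m-n})+m^{-n-1},\qquad\ell_m:=\lfloor\log_2(1/v_m)\rfloor .
$$
Then $1\le\ell_m\le N\log_2m$ and $v_m\le2^{-\ell_m}<2v_m$. Using monotonicity again,
\begin{equation}\label{eq:cond}
\sum_{m_0\le m\le k}v_m\,m^{n-1}\ll_n1+\Sigma_\psi(2^k).
\end{equation}
Let $\cF$ consist of all boxes $(\bt,\ell_m,\bg)$ with $m\ge m_0$ and $T\in\{m,m+\ell_m\}$.

\begin{lemma}\label{lem:hit}
Every $\by\in\cS^\times_n(\psi;\bg)\cup\cD^\times_n(\psi)$ hits a box of $\cF$.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:sim} holds with $2^{m-1}<q\le2^m$ and $m\ge m_0$. The product in \eqref{eq:sim} is less than $\psi(2^{m-n})\le2^{-m-\ell_m-n}$. So the numbers
$$
t_i':=\lfloor-\log_2\dz{qy_i-\gamma_i}\rfloor\in\N\cup\{\infty\}
$$
have sum at least $m+\ell_m$. Any integers $0\le t_i\le t_i'$ with sum $m+\ell_m$ then satisfy \eqref{eq:hitS}.

Suppose that \eqref{eq:dual} holds with $\Pi_+(\ba)\ge2^{m_0}$. Put $t_i:=\lceil\log_2\max\{1,|a_i|\}\rceil$ and $m:=T\ge m_0$. Then $\Pi_+(\ba)\ge2^{m-n}$, so $\dz{\ba\cdot\by}<\psi(2^{m-n})\le2^{-T-\ell_m}$. This is \eqref{eq:hitD}.
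\end{proof}

\subsection{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
A box of $\cF$ of level $k$ arises from some $m$ with $k/3\le m\le k$. Given $k$ and $m$, there are two choices for $T$, and each determines $t_*$. This leaves $O(k^{n-2})$ choices for $\bt$. By \eqref{eq:cond}, the boxes of level $k$ have total volume
$$
\ll_nk^{n-2}\sum_{k/3\le m\le k}v_m\ll_n\frac{1+\Sigma_\psi(2^k)}k\ll_n\frac{\omega+o(1)}{\log k}.
$$
For a box of level $k$, the sum \eqref{eq:sparse} involves $O_n(\log k)$ levels, all between $k/2$ and $k$. Hence there is $c_n>0$ such that, for any $\omega'>\omega$, the family $\cF$ is $c_n\omega'$-sparse when $m_0$ is large. Its boxes have $s\ge m_0$.

Let $C$ be the constant of Theorem~\ref{thm:general}. If $Cc_n\omega<1$, then \eqref{eq:dim} and Lemma~\ref{lem:hit} show, on letting $\omega'\to\omega$, that the dimension in \eqref{eq:main} is at least $d-Cc_n\omega$. If $Cc_n\omega\ge1$, then $d-dCc_n\omega\le0$. So \eqref{eq:main} holds in all cases with the constant $dCc_n$.

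Now suppose that $\Sigma_\psi$ is bounded. Each $m$ gives $O(m^{n-1})$ boxes. By \eqref{eq:cond}, for any small $\ep>0$ the total volume of $\cF$ is at most $\ep$ when $m_0$ is large. Then $\cF$ is $\ep$-sparse, and \eqref{eq:meas} gives $\mu(X(\cF))\ge(1-\ep)e^{-C\ep}\mu(B)$. As $\ep$, $B$ and $B_0$ are arbitrary, Lemma~\ref{lem:hit} yields the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mad}]
Take $\psi(q)=\ep/h(q)$ for large $q$. Then $\Sigma_\psi(Q)\sim\ep\log Q/\log\log Q$. By Theorem~\ref{thm:mult}, both lower limits are at least $\ep$ on a subset of $\cM$ of dimension at least $\dim\cM-C\ep$. Now let $\ep\to0$.
\end{proof}

\section{Weighted approximation}\label{sec:weight}

\begin{proof}[Proof of Theorem~\ref{thm:weight}]
For a tuple $(\psi_1,\dots,\psi_n;\bg)$ and $0<c\le1$, put
$$
t_i'(m):=\big\lfloor-\log_2\big(c\psi_i(2^{m-1})\big)\big\rfloor,\qquad T'(m):=\sum_it_i'(m)\qquad(m\in\N).
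$$
The $t_i'(m)$ are non-negative and non-decreasing in $m$. Suppose that $2^{m-1}<q\le2^m$ and $\dz{qy_i-\gamma_i}<c\psi_i(q)$ for all $i$. Then $\by$ hits every box $(\bt,\ell,\bg)$ with
\begin{equation}\label{eq:wbox}
t_i\le t'_i(m)\quad(1\le i\le n),\qquad T=m+\ell .
\end{equation}

Suppose that we are given $r$ tuples with $q\psi_1(q)\cdots\psi_n(q)$ bounded, and fix a large $\ell$. If $c$ is small enough, then $T'(m)\ge m+\ell$ for all $m$ and all the tuples. For each tuple we can therefore choose vectors $\bt(m)$ satisfying \eqref{eq:wbox}, where $\bt(m+1)$ is obtained by adding $1$ to one coordinate of $\bt(m)$. The levels of the boxes $(\bt(m),\ell,\bg)$ increase strictly with $m$. So the family of all these boxes has at most $r$ members of each level. After finitely many are discarded, it is $\eta$-sparse with
$$
\eta=r(4N\ell+1)2^{-\ell},
$$
and all its boxes have $s\ge s_0$. A point that hits none of them is badly approximable for every tuple. Now apply \eqref{eq:dim} and let $\ell\to\infty$.

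Finally, suppose that $\sum_q\psi_1(q)\cdots\psi_n(q)<\infty$. Take $c=1$ and
$$
\ell_m:=\min\{T'(m)-m,\ \lfloor2\log_2m\rfloor\}.
$$
By monotonicity $\sum_m2^{-\ell_m}<\infty$. For each $m\ge m_0$ choose one box satisfying \eqref{eq:wbox} with $\ell=\ell_m$. For any small $\ep>0$ and large $m_0$, these boxes form an $\ep$-sparse family of total volume at most $\ep$. Every point of $\cS_n(\psi_1,\dots,\psi_n;\bg)$ hits one of them. So \eqref{eq:meas} completes the proof, as in \S\ref{sec:mult}.
\end{proof}

\end{document}
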